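\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bo}{\mathbf{o}}

\title{Infinitely many non-Sasakian Einstein metrics on high-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

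\begin{document}

\begin{abstract}
For all large $n\equiv 3 \bmod 4$, we construct infinitely many Einstein metrics on the standard sphere $S^n$, none of which is Sasakian. Their volumes decrease strictly to a positive limit, so the volume spectrum of Einstein metrics on $S^n$ has a non-zero accumulation point. This extends B\"ohm's phenomenon on $S^5,\dots,S^9$ to spheres of arbitrarily large dimension.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is Einstein if $\Ric(g)=\Lambda g$ for a constant $\Lambda$. When $\Lambda>0$ we rescale so that $\Lambda=1$. The volume is then constant on each connected component of the moduli space of Einstein metrics \cite[Corollary 12.52]{Bes}, and it is the usual invariant for telling families apart.

Deciding how many Einstein metrics a sphere carries is a classical problem, and two sources of infinitely many families are known in dimension at least $5$. The first is the theorem of B\"ohm \cite{B98}, who found infinite sequences on $S^5,\dots,S^9$. His metrics converge to a singular space of positive volume. They come from an oscillation around the Ricci-flat cone over $S^p\times S^q$, which occurs only for $p+q\le 8$. The second source is Sasakian geometry. After the work of Boyer--Galicki--Koll\'ar \cite{BGK} and Collins--Sz\'ekelyhidi \cite{CS}, Liu--Sano--Tasin \cite{LST} obtained infinitely many families of Sasaki-Einstein metrics on all odd-dimensional spheres of dimension at least $5$. The volumes of these families tend to zero. This is unavoidable: by a theorem of Xu--Zhuang \cite{XZ}, zero is the only accumulation point of the volumes of Sasaki-Einstein manifolds of a fixed dimension.

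Outside Sasakian geometry, the literature on spheres of dimension at least $10$ contains, as far as we know, only finitely many examples in each dimension. These are the homogeneous metrics classified by Ziller \cite{Zil} and the metrics on $S^{10},\dots,S^{13}$ of Nienhaus--Wink \cite{NW}, Buttsworth--Hodgkinson \cite{BH} and Wang \cite{Wan}. One may therefore ask whether a high-dimensional sphere can carry infinitely many families for any reason other than the Sasakian one, and whether a lower volume bound forces finiteness. The following theorem answers both questions.

\begin{thm}\label{thm:main}
For every sufficiently large integer $n\equiv 3\bmod 4$, the standard sphere $S^n$ admits a sequence of metrics $g_m$ with $\Ric(g_m)=g_m$ and the following properties.
\begin{enumerate}
\item[(i)] The volumes $\Vol(g_m)$ decrease strictly to a positive limit.
\item[(ii)] No constant multiple of $g_m$ is Sasakian.
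\item[(iii)] Writing $n=4k+7$, each $g_m$ is invariant under a linear cohomogeneity one action of $\Sp(k+1)\times\Sp(1)\times\Sp(1)$.
\end{enumerate}
\end{thm}

In particular, the discreteness theorem of Xu--Zhuang has no analogue for general Einstein metrics on these spheres.

\begin{cor}\label{cor:components}
For $n$ as above there is $v>0$ such that the moduli space of Einstein metrics on $S^n$ has infinitely many connected components of volume at least $v$.
\end{cor}

One of the factors $\Sp(1)$ acts freely, which gives the following.

\begin{cor}\label{cor:forms}
Parts (i) and (ii) of Theorem \ref{thm:main} also hold on $S^n/\Gamma$ for every finite subgroup $\Gamma\subset\Sp(1)$ acting by scalars on $\bH^{k+2}$. In particular they hold on $\mathbb{RP}^n$.
\end{cor}

We do not compute the least admissible $n$. Our method does not produce infinitely many Einstein metrics on even-dimensional spheres, and it says nothing about exotic spheres.

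\medskip

Here is the idea of the proof. Consider the Hopf fibration of the subsphere $S^{4k+3}\subset S^{4k+7}$. A Hopf fibre and a normal sphere together form a copy of $S^3\times S^3$. Shrinking both gives a space with a singularity along $\HP^k$, modelled on the cone over $S^3\times S^3$. This cone has dimension $7$ for every $k$, so it lies in B\"ohm's oscillatory range.

The difficulty is that the boundary value problem for an Einstein metric with such a singularity has one more equation than unknowns. In B\"ohm's setting an explicit sine cone solves it, and no such solution is available here. We remove the extra equation by a symmetry. If the metrics are allowed to be non-diagonal, there is an involution which exchanges the two factors of $S^3\times S^3$, extends across the opposite singular orbit, and reverses the sign of the oscillating mode. Among metrics fixed by this involution the count is correct.

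In Section \ref{s:setup} we write down the equations. In Section \ref{s:singular} we solve the symmetric problem for large $k$, by comparison with a shrinking soliton on the cone. In Section \ref{s:infinite} we smooth the singularity in infinitely many ways. In Section \ref{s:volume} we identify the difference of two consecutive volumes with a symplectic area, and finish the proof.

The smoothing by a Ricci-flat metric with oscillating tail is B\"ohm's idea \cite{B98,B99}. It was recently applied by Siffert \cite{Sif} to triply warped metrics on some products of spheres of dimension at most $9$. Cohomogeneity one metrics built on the quaternionic Hopf fibration were studied in \cite{B98,Chi}. The appearance of solitons as limits of Einstein metrics with a large fibre is familiar from \cite[\S6]{Per} and \cite{HPW}. Finally, the off-diagonal coefficient of our metrics is an $\Sp(1)$ Yang--Mills field, and its oscillation resembles that of the Bartnik--McKinnon solutions \cite{BM}.

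\section{Invariant metrics on spheres}\label{s:setup}

\subsection{The Einstein equations}
Let $k\ge2$, and put $N=4k$, $\delta=1/N$ and $n=N+7$. The group $G=\Sp(k+1)\times\Sp(1)\times\Sp(1)$ acts on $S^n\subset\bH^{k+1}\oplus\bH$ by
\[
(\mathsf A,\mathsf p,\mathsf q)\cdot(u,v)=(\mathsf Au\mathsf p^{-1},\mathsf qv\mathsf p^{-1}).
\]
The principal orbit is $S^{N+3}\times S^3$, and the singular orbits are $S^{N+3}$ and $S^3$. On the principal orbit consider the $\Imm\bH$-valued forms $\theta=u^*du$ and $\sigma=\bar v\,dv$. Write the round metric of $S^{N+3}$ as $g_H+|\theta|^2$, where $g_H$ is pulled back from $\HP^k$. The isotropy representation is $\bH^k\oplus\Imm\bH\oplus\Imm\bH$, so the invariant metrics on the principal part take the form
\begin{equation}\label{eq:metric}
g=dt^2+b(t)^2g_H+a(t)^2|\theta-w(t)\sigma|^2+c(t)^2|\sigma|^2 .
\end{equation}

Put $W=w(1-w)$. Each orbit submerses onto $S^3$ with totally geodesic fibres, and the connection $w\sigma$ has curvature $-W\sigma\wedge\sigma$. By O'Neill's formula the orbit has scalar curvature
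\[
S=\frac6{a^2}+\frac{N(N+8)}{b^2}-\frac{3Na^2}{b^4}+\frac6{c^2}-\frac{6W^2a^2}{c^4}.
\]
Its volume is proportional to $V=a^3b^Nc^3$. Its mean curvature is $H=V'/V$, and its shape operator $L$ satisfies
\[
|L|^2=3\frac{a'^2}{a^2}+N\frac{b'^2}{b^2}+3\frac{c'^2}{c^2}+\frac{3a^2w'^2}{2c^2}.
\]
The isotropy representation has no trivial summand, so the mixed Ricci curvature vanishes. With $\Delta f=f''+Hf'$, the equation $\Ric(g)=\Lambda g$ becomes (see \cite{EW})
\begin{equation}\label{eq:E}
\begin{aligned}
\Delta\log a&=\frac2{a^2}+\frac{Na^2}{b^4}+\frac{2W^2a^2}{c^4}+\frac{a^2w'^2}{2c^2}-\Lambda,\\
\Delta\log b&=\frac{N+8}{b^2}-\frac{6a^2}{b^4}-\Lambda,\\
\Delta\log c&=\frac2{c^2}-\frac{4W^2a^2}{c^4}-\frac{a^2w'^2}{2c^2}-\Lambda,\\
\Delta w&=2\Big(\frac{c'}c-\frac{a'}a\Big)w'+\frac{4W(1-2w)}{c^2},
\end{aligned}
\end{equation}
together with the constraint
\begin{equation}\label{eq:C}
\Phi:=H^2-|L|^2-S+(N+5)\Lambda=0 .
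\end{equation}
Along solutions of \eqref{eq:E} the quantity $V^2\Phi$ is constant. The solutions of \eqref{eq:E} and \eqref{eq:C} are the zero-energy solutions of the Euler--Lagrange equations of
\begin{equation}\label{eq:Lag}
\cL=V\big(S+H^2-|L|^2-(N+5)\Lambda\big).
\end{equation}

The diffeomorphism $(u,v)\mapsto(uv^{-1},v^{-1})$ preserves the family \eqref{eq:metric}. It acts by
\[
\iota\colon(a,b,c,w)\mapsto(a,b,c,1-w).
\]
We write $\bar w=w-\frac12$. A solution is called \emph{symmetric} if $\bar w\equiv0$.

\subsection{The singular orbits}
Let $t$ be the distance from $S^{N+3}$, and let $r$ be the distance from $S^3$. In part (i) below we write $b^{-2}=y_0B^{-2}$ and $b'/b=B'/B$, so that the equations make sense for all real $y_0$.

\begin{lem}\label{lem:ends}
The equations \eqref{eq:E} and \eqref{eq:C} have the following local solutions. Each is unique among analytic solutions and depends analytically on the parameters.
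\begin{enumerate}
\item[(i)] For $(\Lambda,y_0,\omega)\in\bR^3$, a solution with $a,B,w$ even and $c$ odd in $t$, such that $a(0)=B(0)=c'(0)=1$ and $w=\omega t^2+O(t^4)$. If $y_0>0$, the metric extends smoothly over $S^{N+3}$.
\item[(ii)] For $\Lambda=1$ and $(P,\varsigma)\in\bR^2\times\bR$, a solution with $a,b$ odd and $c,w$ even in $r$, such that at $r=0$
\[
a'=b'=1,\qquad a^{-2}-b^{-2}=\delta e^{P_1},\qquad c^{-2}=\delta e^{P_2},\qquad \bar w=\varsigma .
\]
The metric extends smoothly over $S^3$. The solution is symmetric if $\varsigma=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the classical theorem of Briot--Bouquet. Put $\partial=t\,d/dt$, and consider an analytic system $\partial z=f(t^2,z)$ with $f(0,z_0)=0$. If no eigenvalue of $f_z(0,z_0)$ is positive, there is a unique solution which is analytic in $t^2$ and has $z(0)=z_0$. It is analytic in all parameters, real or complex.

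In (i) write $c=te^{t^2\gamma}$ and $w=t^2w_0$. The equations express
\[
(\partial+4)\frac{a'}{ta},\qquad(\partial+4)\frac{B'}{tB},\qquad(\partial+3)(\partial+6)\gamma,\qquad(\partial+6)\frac{w_0'}t
\]
as analytic functions of $t^2$ and the unknowns. At $t=0$ each expression involves only $a,B,w_0$ and the unknowns preceding it in this list. So the theorem applies, with $a(0),B(0),w_0(0)$ free.

In (ii) write $a=re^{r^2\gamma_1}$, $b=re^{r^2\gamma_2}$ and $\partial=r\,d/dr$. The corresponding list is
\begin{gather*}
\partial(\partial+N+6)(\gamma_1-\gamma_2),\qquad(\partial+N+4)\frac{c'}{rc},\qquad(\partial+N+6)\frac{w'}r,\\
(\partial+3)(\partial+2N+6)(3\gamma_1+N\gamma_2),
\end{gather*}
and the first entry is $O(r^2)$. The free data are $c(0)$, $w(0)$ and $2(\gamma_2-\gamma_1)(0)=(a^{-2}-b^{-2})(0)$.

In both cases $V^2\Phi\to0$ at the singular orbit, so \eqref{eq:C} holds. For smoothness in (i), use the coordinate $X=tv\in\bH$. The form $t^2\sigma=\Imm(\bar XdX)$ is smooth, and $w/t^2$ and $(c^2-t^2)/t^4$ are smooth even functions. In (ii) use $X=ru$ in the same way, noting that $r^2\theta$ and $r^4(g_H+|\theta|^2)$ are smooth.
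\end{proof}

\subsection{A polynomial system}
Introduce the scale-invariant variables
\begin{gather*}
A=a',\qquad C=\frac{ac'}c,\qquad Y=\frac{Nab'}b,\qquad Z=aw',\\
x=\frac{a^2}{c^2},\qquad y=\frac{a^2}{b^2},\qquad\ell=\Lambda a^2,\qquad j=N\big((N+8)y-\ell\big).
\end{gather*}
Put $h=3A+Y+3C$ and $\varepsilon=Ny^2=\delta(\ell+\delta j)^2/(1+8\delta)^2$. A dot denotes $d/ds=a\,d/dt$. Then \eqref{eq:E} reads
\begin{equation}\label{eq:P}
\begin{aligned}
\dot A&=(A-h)A+2+\varepsilon+2W^2x^2+\tfrac12xZ^2-\ell,&\dot x&=2x(A-C),\\
\dot C&=(A-h)C+2x-4W^2x^2-\tfrac12xZ^2-\ell,&\dot\ell&=2A\ell,\\
\dot Y&=(A-h)Y+j-6\varepsilon,&\dot w&=Z,\\
\dot Z&=(2C-A-h)Z-8xW\bar w,&\dot{j}&=2Aj-2Y(\ell+\delta j),
\end{aligned}
\end{equation}
and \eqref{eq:C} reads
\begin{equation}\label{eq:PC}
h^2-3A^2-3C^2-\delta Y^2-\tfrac32xZ^2=6+6x-6W^2x^2+j-5\ell-3\varepsilon .
\end{equation}
Let $\cP_\delta$ be the invariant hypersurface \eqref{eq:PC}. The equations are smooth in $\delta$, \emph{including at $\delta=0$}. For $\delta>0$ we also have $\dot y=2y(A-\delta Y)$, so $\ell$ and $y$ do not change sign along orbits.

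Put $\alpha=2/\sqrt5$. The point
\[
\bo\colon\quad A=C=\alpha,\quad x=4,\quad Y=\ell=j=\bar w=Z=0
\]
is an equilibrium. It represents the Ricci-flat cone over the product of two round $3$-spheres. Near $\bo$ we use $(\ell,j,Y,D,x,\bar w,Z)$, where $D=A-C$, as coordinates on all the $\cP_\delta$. The linearization at $\bo$ does not depend on $\delta$:
\begin{gather*}
\dot\ell=2\alpha\ell,\qquad\dot j=2\alpha j,\qquad\dot Y=-5\alpha Y+j,\\
\dot x=8D,\qquad\dot D=-5\alpha D+(x-4),\qquad\dot{\bar w}=Z,\qquad\dot Z=-5\alpha Z-8\bar w .
\end{gather*}
Its eigenvalues are $\alpha$ times
\[
2,\quad2,\quad\tfrac12(-5+\sqrt{65});\qquad-5,\quad\tfrac12(-5-\sqrt{65}),\quad\tfrac12(-5\pm i\sqrt{15}).
\]
Thus $\bo$ is hyperbolic. Its $3$-dimensional unstable manifold consists of symmetric orbits, and its $4$-dimensional stable manifold lies in $\{\ell=j=0\}$. The two non-real eigenvalues belong to the $(\bar w,Z)$-plane, on which $\iota$ acts by $-1$.

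We now fix a neighbourhood of $\bo$, once and for all. Choose linear coordinates $\bz=(\bz^u,\bz^s)$ and norms adapted to the hyperbolic splitting, with $\bz^u=(\ell,Q)$ and $Q\in\bR^2$. In the $(\bar w,Z)$-plane, choose linear coordinates in which the linearization is a rotation composed with a dilation. Let $\vartheta$ be the polar angle in these coordinates, oriented so that it increases when $(\bar w,Z)$ turns clockwise. The equations for $(\bar w,Z)$ are linear and homogeneous, with coefficients depending on $\bz$. Hence
\[
\dot\vartheta=f(\bz,\vartheta),\qquad f(\bo,\vartheta)=\sqrt3,
\]
with $f$ smooth. Let $C_*$ bound $|f_\bz|$ near $\bo$. Choose a box $\cN=B^u\times B^s$ so small that, for all small $\delta\ge0$, the local unstable manifold is a graph over $B^u$ and
\begin{equation}\label{eq:box}
A>0,\qquad f\ge1,\qquad|f_\vartheta|\le\frac\alpha2,\qquad|\dot\bz^u|\le\frac{\alpha}{16C_*}\qquad\text{on }\cN .
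\end{equation}
We also take $\cN$ small enough for the form of the inclination lemma recalled in Subsection \ref{ss:pass}.

\section{A singular Einstein metric}\label{s:singular}

All solutions in this section are symmetric, and $\Lambda=1$.

\subsection{The limit $\delta=0$}
For $\delta=0$ the equations describe $7$-dimensional shrinking gradient solitons. The Ricci-flat cone with potential $t^2/2$ gives the orbit
\[
\gamma_0\colon\quad A=C=\alpha,\quad x=4,\quad Y=-\alpha t^2,\quad\ell=\alpha^2t^2,\quad j=\ell(t^2-7),
\]
where $d/ds=\alpha t\,d/dt$. It lies on the unstable manifold of $\bo$. Fix $\ell_0>0$ so small that the part of $\gamma_0$ with $\ell\le\ell_0$ lies in the interior of $\cN$. Set
\[
\Sigma=\cN\cap\{\ell=\ell_0\},\qquad\Sigma^\iota=\Sigma\cap\{\bar w=Z=0\}.
\]
These have dimensions $6$ and $4$. Let $\Gamma^-_\delta(Q)\in\Sigma^\iota$ be the point of the local unstable manifold over $(\ell_0,Q)$. Then $\Gamma_\delta^-$ is an embedded surface, and $\Gamma^-_\delta\to\Gamma^-_0$ in $C^1$ as $\delta\to0$. Write $\gamma_0\cap\Sigma=\{\Gamma_0^-(Q^0)\}$.

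\subsection{Solutions closing up at $S^3$}
Consider the solutions of Lemma \ref{lem:ends}(ii) with $\varsigma=0$. Their domains become unbounded as $N\to\infty$, and we need variables in which they can be controlled uniformly. In this subsection a prime denotes $d/dr$, and $H$ is computed with respect to $r$. Put
\[
U_1=a^{-2}-b^{-2},\qquad U_2=c^{-2},\qquad\pi_i=\frac{U_i'}{2U_i},\qquad\beta=\frac{b'}b .
\]
We use $\rho=N-b^2$ as the independent variable, and set $\chi=1-\delta\rho$. The unknowns $\nu_1,\nu_2,\mu_1,\mu_2,\kappa$ are defined by
\[
\nu_i=\log(\rho U_i),\qquad\mu_i=N\beta\pi_i,\qquad R:=Nb'^2=\rho-\kappa\chi .
\]
They are analytic in $r^2$, hence in $\rho$ near $\rho=N$, and $\nu(N)=P$. We have
\[
y=\frac{\delta\rho}{\delta\rho+e^{\nu_1}\chi},\qquad\zeta:=\frac{1-y}\chi=\frac{e^{\nu_1}}{\delta\rho+e^{\nu_1}\chi}.
\]
Put $M=(1-y)\mu_1+\mu_2$. The definitions give $a'/a=y\beta-(1-y)\pi_1$ and $b^{-2}-\beta^2=\delta(1+\delta\kappa)$. From these and \eqref{eq:E} we obtain
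\[
\frac H{N\beta}=1+3\delta y-\frac{3\chi M}R,\qquad\beta'+H\beta=\frac{\rho+8-6y}{N\chi},\qquad\pi_i'+H\pi_i=1+F_i,
\]
where
\begin{align*}
F_1&=-(2+4y)U_1-\frac{U_2^2}{8U_1}+2\delta y(1+\delta\kappa-2\mu_1)-\frac{2y\chi\mu_1^2}R,\\
F_2&=-2U_2+\frac{(1-y)U_2^2}{4U_1}.
\end{align*}
Since $\rho'=-2N\chi\beta$ and $N^2\beta^2=R/\chi$, this yields
\begin{equation}\label{eq:far}
\frac{d\nu_i}{d\rho}=\frac1\rho-\frac{\mu_i}R,\qquad2\chi\frac{d\mu_i}{d\rho}=\mu_i-1-\frac{E_i}\rho,\qquad\chi\frac{d\kappa}{d\rho}=\kappa+E_0,
\end{equation}
with
\begin{align*}
E_0&=9\zeta+3y(1+\delta\kappa)+3M,\\
E_i&=\rho F_i+\rho\mu_i\Big(\frac{\kappa\chi+8-6y+6\chi M}R-6\delta y\Big)\qquad(i=1,2).
\end{align*}
The $E_i$ are analytic functions of $\nu,\mu,\kappa$, of $\delta\rho\in[0,1]$ and of $1/\rho$. So \eqref{eq:far} also makes sense for $\delta=0$, where $\chi=\zeta=1$ and $y=0$.

The variables of \eqref{eq:P}, with $t$ increasing towards $S^3$, are recovered from
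\begin{equation}\label{eq:dict}
\begin{gathered}
\ell=(1-y)\rho e^{-\nu_1},\qquad x=(1-y)e^{\nu_2-\nu_1},\qquad j=\ell(\rho+8)/\chi,\\
Y=-\sqrt{\ell R/\chi},\qquad C=\mu_2\sqrt{\ell\chi/R},\qquad A=(1-y)\mu_1\sqrt{\ell\chi/R}+\delta yY,
\end{gathered}
\end{equation}
and $ds/d\rho=\frac12(\ell\chi R)^{-1/2}$. These formulas are regular at $\delta=0$. The orbit $\gamma_0$ corresponds to
\[
\rho=t^2-15,\qquad\kappa=-15,\qquad\mu_i=1,\qquad\nu_i=P_i^0+\log\frac\rho{\rho+15},
\]
where $P^0=(\log\frac54,\log5)$.

\begin{lem}\label{lem:far}
There are constants $\rho_0,K,C_0$ such that, for all large $N$ and all $P\in\bC^2$ with $|P_i-P_i^0|\le\frac12$, the above solution of \eqref{eq:far} exists on $[\rho_0,N]$ and satisfies
\begin{equation}\label{eq:bounds}
|\kappa|\le K,\qquad|\mu_i-1|+|\nu_i-P_i|\le C_0/\rho .
\end{equation}
As $N\to\infty$ these solutions converge, locally uniformly and together with their derivatives in $P$. The limit is a holomorphic family of solutions of the system with $\delta=0$ on $[\rho_0,\infty)$. It satisfies \eqref{eq:bounds}, and for $P=P^0$ it is $\gamma_0$.
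\end{lem}

\begin{proof}
Consider the region $|\nu_i-P_i^0|\le1$, $|\mu_i-1|\le1$, $|\kappa|\le K$. There $\operatorname{Re}e^{\nu_1}$ has a positive lower bound. Since $\delta\rho+\chi=1$, both $y$ and $\zeta$ are bounded by absolute constants. So we can fix $K\ge100$ such that $|E_0|\le K/2$ in the region whenever $\delta K\le1$. For $\rho\ge2K$ we have $|R|\ge\rho/2$, and $E_1,E_2$ are bounded by a constant $C_1$.

At $\rho=N$ we have $\chi=0$, $y=1$ and $R=N$. The last two equations of \eqref{eq:far} become linear equations for the values of $\mu$ and $\kappa$. They give $\mu_i=1+O(\delta)$ and $\kappa=-9e^{P_1}-6+O(\delta)$. So the solution starts in the interior of the region.

For $q=1,2$, a solution of $q\chi\,d\varphi/d\rho=\varphi+E$ which is bounded near $\rho=N$ is given by
\begin{equation}\label{eq:kernel}
\varphi(\rho)=-\int_\rho^NE(\rho')\,\frac1{q\chi(\rho')}\exp\Big(-\int_\rho^{\rho'}\frac{d\rho''}{q\chi(\rho'')}\Big)d\rho' .
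\end{equation}
The kernel is positive and has total mass one. Hence $|\kappa|\le K/2$ and $|\mu_i-1|\le C_1/\rho$ as long as the solution stays in the region. Also
\begin{equation}\label{eq:nu}
\frac{d\nu_i}{d\rho}=-\frac{\kappa\chi+\rho(\mu_i-1)}{\rho R}=O(\rho^{-2}),
\end{equation}
so $|\nu_i-P_i|=O(1/\rho)$. If $\rho_0$ is large, these estimates prevent the solution from reaching the boundary of the region on $[\rho_0,N]$. This proves existence and \eqref{eq:bounds}.

By the Arzel\`a--Ascoli theorem the solutions subconverge, as $N\to\infty$, to solutions with $\delta=0$ which satisfy \eqref{eq:bounds}. Such a solution is determined by $P$. To see this, take two of them. Let $d_\nu,d_\mu,d_\kappa$ be the suprema over $[\rho_0,\infty)$ of the differences of $\nu$, $\rho(\mu-1)$ and $\kappa$. Formula \eqref{eq:kernel} holds with $N=\infty$, and now $E_0=9+3\mu_1+3\mu_2$. Together with \eqref{eq:nu} it gives
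\[
d_\nu+d_\kappa\le\frac{C_2}{\rho_0}(d_\kappa+d_\mu),\qquad d_\mu\le C_2\Big(d_\nu+d_\kappa+\frac{d_\mu}{\rho_0}\Big),
\]
with $C_2$ independent of $\rho_0$. So all three vanish if $\rho_0$ is large.

Thus the whole sequence converges, and for $P=P^0$ the limit is $\gamma_0$. The solutions are holomorphic in $P$ and uniformly bounded, so Vitali's theorem gives the remaining assertions.
\end{proof}

Now let $P$ be real and close to $P^0$, and let $\delta\ge0$ be small. By \eqref{eq:dict}, Lemma \ref{lem:far} gives orbits of \eqref{eq:P} in $\cP_\delta$; for $\delta=0$ this follows by passing to the limit. At $\rho=\rho_0$ they are close to $\gamma_0$. Followed backwards in $s$, they meet $\Sigma$ transversally after a bounded time. Call the intersection point $\Gamma^+_\delta(P)\in\Sigma^\iota$. Then $\Gamma_\delta^+\to\Gamma_0^+$ in $C^1$ near $P^0$, and $\Gamma_0^+(P^0)=\Gamma_0^-(Q^0)$.

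\subsection{Transversality}

\begin{prop}\label{prop:singular}
For all large $N$ there is a point $(Q_\infty,P_\infty)$ near $(Q^0,P^0)$ at which the map
\[
(Q,P)\mapsto\Gamma^-_\delta(Q)-\Gamma^+_\delta(P)\in\bR^4
\]
vanishes and has invertible differential.
\end{prop}

\begin{proof}
By $C^1$ convergence, it suffices to show that the differential at $(Q^0,P^0)$ is injective when $\delta=0$. Suppose that $d\Gamma_0^-(\hat Q)=d\Gamma_0^+(\hat P)$. Transport this vector along $\gamma_0$ by the linearized flow, and let $\varphi(t)$ and $\psi(t)$ be its $x$- and $A$-components.

The vector is tangent to the unstable manifold, so $\varphi,\psi\to0$ as $t\to0$. Since $x$ and $A$ are constant on $\gamma_0$, we may also compute $\varphi$ and $\psi$ by differentiating \eqref{eq:dict} in $P$ at fixed $\rho$. By \eqref{eq:bounds} and Cauchy's estimates,
\begin{equation}\label{eq:limits}
\varphi\to4(\hat P_2-\hat P_1),\qquad\psi\to-\tfrac\alpha2\hat P_1\qquad\text{as }t\to\infty .
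\end{equation}

For symmetric solutions with $\delta=0$ we have
\[
\dot x=2xD,\qquad\dot D=(A-h)D+2-2x+\tfrac38x^2 .
\]
On $\gamma_0$ we have $A-h=\alpha(t^2-5)$. Linearizing gives
\begin{equation}\label{eq:lin}
\big(t^{d}e^{-t^2/2}\varphi'\big)'=10\,t^{d-2}e^{-t^2/2}\varphi
\end{equation}
with $d=6$, where the prime is again $d/dt$.

A non-zero solution of \eqref{eq:lin} which tends to $0$ as $t\to0$ is unbounded. Indeed, up to sign there is a point at which $\varphi>0$ and $\varphi'>0$. From then on $t^de^{-t^2/2}\varphi'$ increases, so $\varphi\to\infty$. Hence $\varphi\equiv0$ by \eqref{eq:limits}.

Our vector is therefore tangent to the invariant set $\{x=4,\ D=0\}$. On this set put $J=A-h$. Equations \eqref{eq:P} and \eqref{eq:PC} give
\[
\dot A=JA+4-\ell,\qquad\dot J=2AJ+5A^2+4 ,
\]
and hence
\[
\ddot A=(2A+J)\dot A+A(5A^2-4).
\]
Linearizing along $\gamma_0$ shows that $\psi$ satisfies \eqref{eq:lin} with $d=4$. So $\psi\equiv0$ as well. Now \eqref{eq:limits} gives $\hat P=0$. Then $\hat Q=0$, because $\Gamma_0^-$ is an embedding.
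\end{proof}

From now on we fix such an $N$. Let $\bz_\infty=\Gamma_\delta^-(Q_\infty)$. The orbit through $\bz_\infty$ is an Einstein metric which is smooth along $S^3$. At the other end $b$ has a positive limit, and the fibres $S^3\times S^3$ shrink conically to $\HP^k$.

\section{An infinite sequence of Einstein metrics}\label{s:infinite}

\subsection{B\"ohm's Ricci-flat metric}
We use the following result of B\"ohm \cite{B98,B99}; see also \cite{NW}.

\begin{thm}\label{thm:bohm}
There is a complete Ricci-flat metric $dt^2+\tilde a^2g_{S^3}+\tilde c^2g_{S^3}$ on $S^3\times\bR^4$ with $\tilde a(0)=1$ and $\tilde c(0)=0$, such that $\tilde a/t$, $\tilde c/t$, $\tilde a'$ and $\tilde c'$ tend to $\sqrt{2/5}$ as $t\to\infty$.
\end{thm}

If $\Lambda=y_0=0$ in Lemma \ref{lem:ends}(i), then $B\equiv1$. The remaining equations say that
\[
dt^2+a^2|\theta-w\sigma|^2+c^2|\sigma|^2
\]
is Ricci-flat, where now $(u,v)\in S^3\times S^3$. Rewrite this metric as
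\[
dt^2+\tilde a^2|\theta-\tilde w(\theta-\sigma)|^2+\tilde c^2|\theta-\sigma|^2,\qquad\tilde w=\frac{1-xW}{1+x(1-w)^2}.
\]
The diffeomorphism $(u,v)\mapsto(u^{-1},vu^{-1})$ shows that $(\tilde a,\tilde c,\tilde w)$ satisfies the same equations as $(a,c,w)$. Near $t=0$ we have $\tilde w=(1-\omega)t^2+O(t^4)$.

The forms $|\theta|^2$ and $|\theta-\sigma|^2$ are the round metrics in the coordinates $u$ and $uv^{-1}$. So the metric of Theorem \ref{thm:bohm} is the solution with $(\Lambda,y_0,\omega)=(0,0,1)$. It has $\tilde w\equiv0$ and
\[
a^2=\tilde a^2+\tilde c^2,\qquad w=\tilde c^2/a^2,\qquad c=\tilde a\tilde c/a .
\]
Its orbit therefore converges to $\bo$. Since $w(0)=0$ and the equations for $(\bar w,Z)$ are linear and homogeneous, $(\bar w,Z)$ never vanishes on it.

Fix $t_1$ so large that this orbit lies in the interior of $\cN$ for $t\ge t_1$. Let $\mathcal D\subset\cP_\delta$ be the set of states at $t=t_1$ of the solutions with $(\Lambda,y_0,\omega)$ near $(0,0,1)$.

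\begin{lem}\label{lem:disc}
The set $\mathcal D$ is a $3$-dimensional disc which meets the stable manifold of $\bo$ transversally.
\end{lem}

\begin{proof}
The stable manifold has codimension $3$. So it suffices to show that a variation $(\hat\Lambda,\hat y_0,\hat\omega)$ which is tangent to it must vanish.

The stable manifold lies in $\{\ell=y=0\}$, while $\ell=\Lambda a^2$ and $y=y_0a^2/B^2$. Hence $\hat\Lambda=\hat y_0=0$. Let $\varphi$ be the variation of $\tilde w$. Then $\varphi=-\hat\omega t^2+O(t^4)$, and the last equation of \eqref{eq:E} gives
\[
(\tilde a^5\tilde c\,\varphi')'=4\tilde a^5\tilde c^{-1}\varphi .
\]
If $\hat\omega\ne0$, it follows that $|\varphi|$ is increasing on $(0,\infty)$.

On the other hand, $\tilde w$ is a smooth function near $\bo$ which vanishes on B\"ohm's orbit. Vectors tangent to the stable manifold decay under the linearized flow, so $\varphi\to0$. Thus $\hat\omega=0$.
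\end{proof}

\subsection{Passing the cone}\label{ss:pass}
We apply the inclination lemma \cite[Chapter 2, \S7]{PdM}, in the form given by its proof with invariant cone fields. After shrinking $\mathcal D$, there is $s_0$ with the following properties.
\begin{itemize}
\item For $s\ge s_0$ and $\bz^u\in B^u$ there is a unique orbit segment $\bz(\tau;\bz^u,s)$, $0\le\tau\le s$, in $\cN$ which starts on $\mathcal D$ and ends over $\bz^u$. It depends smoothly on $(\bz^u,s)$.
\item As $s\to\infty$, its initial point tends to the point of $\mathcal D$ with parameters $(0,0,1)$. Its end point $\bz^-(\bz^u,s)$ tends, in $C^1$ as a function of $\bz^u$, to the point of the local unstable manifold over $\bz^u$.
\item We have $|\partial\bz(\tau)/\partial\bz^u|\le C_3e^{-\alpha(s-\tau)}$, and one can take $C_3=2$ for $\tau\ge s_0$. Here we use that all unstable eigenvalues exceed $\alpha$.
\end{itemize}
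The pair $(\bar w,Z)$ does not vanish on $\mathcal D$, hence it does not vanish on these segments. Fix a branch of $\vartheta$ on $\mathcal D$, continue it along the segments, and let $\vartheta^-(\bz^u,s)$ be its final value.

\begin{lem}\label{lem:turn}
As $s\to\infty$ we have $\partial_s\bz^-\to0$ uniformly. For large $s$, the derivative $\partial\vartheta^-/\partial\bz^u$ is uniformly bounded and $\partial_s\vartheta^-\ge\frac12$.
\end{lem}

\begin{proof}
Prolonging a single orbit segment gives the identities
\[
\partial_s\bz^-=\dot\bz-\frac{\partial\bz^-}{\partial\bz^u}\,\dot\bz^u,\qquad\partial_s\vartheta^-=f-\frac{\partial\vartheta^-}{\partial\bz^u}\,\dot\bz^u .
\]
The first expression tends to $0$, because the limiting graph is invariant under the flow.

For the second, differentiate $\dot\vartheta=f(\bz,\vartheta)$ with respect to $\bz^u$ and use \eqref{eq:box}. This gives
\[
\Big|\frac{\partial\vartheta^-}{\partial\bz^u}\Big|\le O(e^{-\alpha s/2})+C_*\int_0^se^{\alpha(s-\tau)/2}\Big|\frac{\partial\bz(\tau)}{\partial\bz^u}\Big|d\tau\le\frac{4C_*}\alpha+o(1).
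\]
By \eqref{eq:box} again, $\partial_s\vartheta^-\ge1-\frac14-o(1)$.
\end{proof}

\subsection{Matching}\label{ss:match}
Near $\bz_\infty$ we have $\ell>0$ and $y>0$. We normalize $\Lambda=1$, so that $\Sigma$ is the hypersurface $a^2=\ell_0$. Let $p_b,p_c,p_w$ be the momenta of \eqref{eq:Lag} conjugate to $\log b,\log c,w$. Since $a'\ne0$, the constraint can be solved for the momentum of $\log a$. Hence
\[
\mathsf e=(\log b,\log c,p_b,p_c),\qquad\eta=(\bar w,p_w)
\]
are coordinates on $\Sigma$ near $\bz_\infty$. The involution $\iota$ fixes $\mathsf e$ and reverses $\eta$. Note that $p_w=-3VaZ/c^2$ is a negative multiple of $Z$.

Write $\big(\mathsf e^-(Q,s),\eta^-(Q,s)\big)$ for the coordinates of $\bz^-((\ell_0,Q),s)$. As $s\to\infty$, we have $\mathsf e^-\to\mathsf e\circ\Gamma_\delta^-$ and $\eta^-\to0$, both in $C^1$ as functions of $Q$. Moreover $\eta^-\ne0$.

For $(P,\varsigma)$ near $(P_\infty,0)$, the solution of Lemma \ref{lem:ends}(ii) reaches $\Sigma$ at a point
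\[
\big(\mathsf e^+(P,\varsigma),\ \varsigma\,\eta^+(P,\varsigma)\big),
\]
where $\mathsf e^+$ and $\eta^+$ are smooth and $\mathsf e^+(\cdot,0)=\mathsf e\circ\Gamma_\delta^+$. The function $\bar w/\varsigma$, or its limit when $\varsigma=0$, solves a linear homogeneous second order equation and equals $1$ at $r=0$. Thus $\eta^+\ne0$.

We first match everything except the argument of $\eta$:
\begin{equation}\label{eq:match}
\mathsf e^-(Q,s)=\mathsf e^+(P,\varsigma),\qquad|\eta^-(Q,s)|=\varsigma\,|\eta^+(P,\varsigma)| .
\end{equation}

\begin{prop}\label{prop:curve}
For large $s$, the system \eqref{eq:match} has a solution $(Q,P,\varsigma)(s)$ which is smooth in $s$, has $\varsigma>0$, and tends to $(Q_\infty,P_\infty,0)$. Along this curve the angle
\[
\Theta(s)=\arg\eta^--\arg\eta^+
\]
has derivative bounded below by a positive constant for large $s$.
\end{prop}

\begin{proof}
As $s\to\infty$, the system \eqref{eq:match} converges in $C^1$ to
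\[
\mathsf e(\Gamma_\delta^-(Q))=\mathsf e^+(P,\varsigma),\qquad0=\varsigma|\eta^+(P,\varsigma)| .
\]
By Proposition \ref{prop:singular}, the point $(Q_\infty,P_\infty,0)$ is a non-degenerate solution of this limit. The implicit function theorem gives the curve, and $\varsigma>0$ because $\eta^-\ne0$.

By Lemma \ref{lem:turn}, the $s$-derivatives of the equations tend to $0$. Hence so does $\frac d{ds}(Q,P,\varsigma)$. It follows that $\frac d{ds}\arg\eta^+\to0$ and $\frac d{ds}\bz^-\to0$, while $\frac d{ds}\vartheta^-\ge\frac12-o(1)$.

Finally, $\eta$ is obtained from $(\bar w,Z)$ by an orientation-reversing linear map which depends smoothly on $\bz$. So $\arg\eta^-$ is a smooth function of $(\bz^-,\vartheta^-)$. Its $\bz$-derivative is bounded, and its $\vartheta$-derivative has a positive lower bound. The assertion about $\Theta$ follows.
\end{proof}

For every large integer $m$ there is therefore a unique large $s_m$ with $\Theta(s_m)=2\pi m$, and $s_m\to\infty$. At $s=s_m$ the two solutions pass through the same point of $\Sigma$. There $\ell$ and $y$ are positive, so the parameters $\Lambda$ and $y_0$ of the first solution are positive. After rescaling it to Einstein constant $1$, the two solutions form a single solution of \eqref{eq:E} and \eqref{eq:C}. By Lemma \ref{lem:ends} it is a smooth $G$-invariant metric $g_m$, with $\Ric(g_m)=g_m$, on
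\[
(S^{N+3}\times D^4)\cup(D^{N+4}\times S^3)=S^n .
\]
The parameters $(\Lambda,y_0)$ tend to $0$ as $m\to\infty$. So on the singular orbit $S^{N+3}$ of $g_m$ we have
\begin{equation}\label{eq:small}
a\to0,\qquad a/b\to0 .
\end{equation}

\section{Volume and curvature}\label{s:volume}

\begin{prop}\label{prop:volume}
For large $m$ we have $\Vol(g_{m+1})<\Vol(g_m)$, and $\inf_m\Vol(g_m)>0$.
\end{prop}

\begin{proof}
The parameters $(P,\varsigma)$ of $g_m$ converge. So the volume of the region between $\Sigma$ and $S^3$ has a positive limit, which proves the second assertion.

For each large $s$, Proposition \ref{prop:curve} gives two solutions with $\Lambda=1$. One runs from $S^{N+3}$ to $\Sigma$, and the other from $\Sigma$ to $S^3$. Let $\cA(s)$ be the sum of the integrals of $\cL$ over these two pieces. The scalar curvature of \eqref{eq:metric} is $S-2H'-H^2-|L|^2$, and it equals $n$. Hence $\cL=2V+2(VH)'$ on a solution. Since $VH$ vanishes at both singular orbits, $\cA(s_m)$ is a fixed positive multiple of $\Vol(g_m)$.

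Both pieces have zero energy, so the first variation of $\cA$ consists of boundary terms of the form $p\,dq$. At the singular orbits these vanish, because all momenta tend to $0$ and the variations of $\log a,\log b,\log c,w$ stay bounded. On $\Sigma$ the value of $a$ is fixed, and the terms in $\log b$ and $\log c$ cancel by \eqref{eq:match}. What remains is
\[
d\cA=p_w^-\,d\bar w^--p_w^+\,d\bar w^+ ,
\]
where the signs $\mp$ refer to the two pieces.

In the $\eta$-plane we have
\[
p_w\,d\bar w=\tfrac12d(\bar wp_w)-\tfrac12|\eta|^2\,d\arg\eta .
\]
The two points $(\bar w^\pm,p_w^\pm)$ have the same norm for all $s$, and they coincide at $s_m$ and $s_{m+1}$. Therefore
\[
\cA(s_{m+1})-\cA(s_m)=-\frac12\int_{s_m}^{s_{m+1}}|\eta^-|^2\,\frac{d\Theta}{ds}\,ds<0 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:sasaki}
For large $m$, no constant multiple of $g_m$ is Sasakian.
\end{prop}

\begin{proof}
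Put $K_0=1/(n-1)$. At a point of the singular orbit $S^{N+3}$, let $\mathcal V$ be the space of tangent vectors $\xi$ such that
\[
\mathrm{Rm}(X_1,X_2)\xi=K_0\big(\langle X_2,\xi\rangle X_1-\langle X_1,\xi\rangle X_2\big)\qquad\text{for all }X_1,X_2 .
\]
The Reeb field of a Sasakian structure would lie in $\mathcal V$. So it suffices to show that $\mathcal V=0$.

Under the isotropy group, the tangent space splits into three inequivalent irreducible summands. They are the horizontal space $\bH^k$, the tangent space $\Imm\bH$ of the Hopf fibre, and the normal space $\bH$. If $\mathcal V\ne0$, it contains one of them, and every plane meeting that summand has curvature $K_0$.

The orbit $S^{N+3}$ is the fixed point set of the last factor $\Sp(1)$, so it is totally geodesic. Its vertical planes, its mixed planes and its totally real horizontal planes have curvature $1/a^2$, $a^2/b^4$ and $1/b^2$ respectively. There are three cases.
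\begin{itemize}
\item If $\Imm\bH\subset\mathcal V$, then $1/a^2=K_0$.
\item If $\bH^k\subset\mathcal V$, then $a^2/b^4=1/b^2$, so $a=b$.
\item If $\bH\subset\mathcal V$, then the Ricci curvature in a vertical direction is $2/a^2+Na^2/b^4+4K_0$, and this must equal $1$.
\end{itemize}
Each of these contradicts \eqref{eq:small} for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of the corollaries]
Take the metrics $g_m$ of Subsection \ref{ss:match} and discard finitely many of them. They are $G$-invariant by construction, and Propositions \ref{prop:volume} and \ref{prop:sasaki} give (i) and (ii).

Metrics of different volumes lie in different components of the moduli space, which gives Corollary \ref{cor:components}. The middle factor $\Sp(1)$ of $G$ acts on $\bH^{k+2}$ by scalars, hence freely on $S^n$. So the $g_m$ descend to $S^n/\Gamma$, which gives Corollary \ref{cor:forms}.
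\end{proof}

\begin{rem}
The construction needs the orbit $S^{N+3}$ to be fibred by $3$-spheres, so that $\iota$ can exchange them with the normal spheres. This is the origin of the congruence $n\equiv3\bmod4$. In particular, the argument has no direct counterpart in even dimensions.
\end{rem}

\end{document}
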